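\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\rat{\mathbb{Q}}
\def\integ{\mathbb{Z}}
\def\ff{\mathbb{F}}
\def\cala{\mathcal{A}}
\def\call{\mathcal{L}}
\def\calm{\mathcal{M}}
\def\caln{\mathcal{N}}
\def\caly{\mathcal{Y}}
\def\calz{\mathcal{Z}}
\def\frg{\mathfrak{g}}
\def\frsp{\mathfrak{sp}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spf}{Spf}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Monodromy and complete families]{Monodromy and complete families of abelian varieties in characteristic $p$}
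\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, the abelian varieties of $p$-rank zero form a complete subvariety $V_0$ of codimension $g$ in the moduli space $\cala_g$, and no complete subvariety has smaller codimension. We show that $V_0$ is the only complete subvariety of codimension $g$, for every $p$ and every $g\ge 43$. More generally, $V_0$ contains every complete subvariety of codimension at most $3g/2-O(\sqrt g)$. The proof rests on a study of monodromy in slope $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, and let $\cala_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. A degenerating abelian variety acquires a torus, and so has positive $p$-rank. Hence the locus $V_0\subset\cala_g$ where the $p$-rank is zero is complete \cite{oortsub}. Its codimension is $g$ \cite{normanoort}, and van der Geer \cite{vdg} showed that every complete subvariety of $\cala_g$ has codimension at least $g$.

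The question of whether $V_0$ is the only way to attain this bound goes back to Oort; see \cite[\S3]{vdgoort} and \cite[\S7]{keelsadun}. In characteristic zero, Keel and Sadun \cite{keelsadun} proved Oort's conjecture that the bound is not attained for $g\ge3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst} have since found the largest dimension of a compact subvariety over $\mathbb C$. The first proof uses the semipositivity of the Hodge bundle, which fails in characteristic $p$, and the second uses the complex Ax--Schanuel theorem. To our knowledge, the literature contains no improvement on van der Geer's bound, valid for a given $p$, for subvarieties not contained in $V_0$.

We approach the question through monodromy. To each slope $\lambda$ of a family of $p$-divisible groups is attached a Galois representation with values in a general linear group over the division algebra $D_\lambda$. Achter and Norman \cite{achternorman}, following a suggestion of Chai, studied when its image is large, that is, open. We use large monodromy in slope $1/2$ to constrain the family itself, and obtain the following.

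\begin{theorem}\label{thmain}
Let $W\subset\cala_g$ be an irreducible complete subvariety of codimension $c$. If
\begin{equation}\label{eqhyp}
c+2\sqrt{c+9}+7<\frac{3g}2,
\end{equation}
then $W\subseteq V_0$.
\end{theorem}

For $c=g$, condition \eqref{eqhyp} holds exactly when $g\ge43$. Since $V_0$ is irreducible for $g\ge 3$ \cite{chaioort}, this answers Oort's question in all large dimensions.

\begin{corollary}\label{cormain}
For every prime $p$ and every $g\ge43$, the $p$-rank zero locus is the only complete subvariety of codimension $g$ in $\cala_g$.
\end{corollary}

The product of an ordinary elliptic curve with the $p$-rank zero locus of $\cala_{g-1}$ is complete of codimension $2g-1$. Thus the constant $3/2$ in \eqref{eqhyp} cannot be raised beyond $2$. We do not determine the best constant, and our method does not decide the range $3\le g\le42$.

Section two collects facts about Newton strata, Igusa varieties and monodromy. Section three contains the main argument. There we suppose that $W$ has a large intersection with a Newton stratum whose slopes are $0$, $1/2$ and $1$. We show that the generic abelian variety of this intersection has a big factor with large monodromy in slope $1/2$. Next, because $W$ has small codimension, it meets the relevant Rapoport--Zink space in an unbounded set. This enlarges the compact monodromy group to a noncompact group of symmetries. These symmetries force the big factor to fill a whole central leaf, and so to degenerate. In section four we reduce Theorem \ref{thmain} to this case. The reduction requires us to specialize inside $W$ without falling into $V_0$, and the appendix supplies the estimate which permits this.

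Several of the ideas have precedents. Deducing large monodromy from D'Addezio's parabolicity theorem \cite{daddezio} follows van Hoften and Xiao \cite{vhx}. The unboundedness argument uses semi-infinite orbits in the manner of \cite{mv} and \cite{ghkr}. Lemma \ref{lemrigid} is related to Chai's rigidity theorem \cite{chairigid}, and its proof imitates the high entropy argument of Einsiedler and Katok \cite{ek}. Our use of purity follows Viehmann \cite{viehmann}.

\section{Background on Newton strata and monodromy}

A counterexample to Theorem \ref{thmain} can be spread out and specialized, so we assume that $k=\bar\ff_p$. We add a symplectic level structure, of level at least three and prime to $p$, so that $\cala_g$ is a smooth irreducible scheme. Subvarieties are closed and irreducible. The determinant $\omega$ of the Hodge bundle is ample on the Satake compactification $\cala_g^*$ \cite{faltingschai}.

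\subsection{Newton polygons and purity}

Let $\nu$ be a symmetric Newton polygon, viewed as a convex function on $[0,2g]$. Let $\lambda_1\le\dots\le\lambda_g\le1/2$ be its first $g$ slopes, and $f(\nu)$ its $p$-rank. We write $\xi\preceq\nu$ if $\xi$ lies on or above $\nu$. The locus $\caln_\nu\subset\cala_g$ with Newton polygon $\nu$ has pure dimension $\#\Delta(\nu)$, where
\[
\Delta(\nu)=\{(a,b)\in\integ^2: 0<a\le g,\ \nu(a)\le b<a\};
\]
see \cite{oorttexel}. A central leaf is a locus on which the polarized $p$-divisible group is geometrically constant. The central leaves of $\caln_\nu$ are smooth and closed in $\caln_\nu$, of dimension
\[
\ell(\nu)=\sum_{i=1}^g(g+1-i)(1-2\lambda_i).
\]
Up to finite covers, each component of $\caln_\nu$ is the product of a central leaf and a family of mutually isogenous abelian varieties \cite{oortfol,oortdim}. Leaves which are not supersingular are irreducible \cite{chaioort}.

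Let $\nu_j$ be the polygon of $p$-rank $j$ whose other slopes equal $1/2$. Then $\nu_{f(\nu)}\preceq\nu$. Put $\delta(\nu)=\sum_{i\le g}(1-2\lambda_i)=g-2\nu(g)$, an integer. By convexity,
\begin{equation}\label{eqdelta}
\nu\preceq\nu_j\quad\text{if and only if}\quad\delta(\nu)\le j.
\end{equation}
For $j\le f(\nu)$, Chebyshev's sum inequality gives
\begin{equation}\label{eqcheb}
\ell(\nu)\ge\ell(\nu_j)+(\delta(\nu)-j)\,\frac{g-j+1}2 .
\end{equation}

\begin{definition}
For a subvariety $Z\subset\cala_g$, let $\nu(Z)$ and $f(Z)$ be the generic Newton polygon and $p$-rank. The \emph{defect} of $Z$ is $e(Z)=\dim\caln_{\nu(Z)}-\dim Z$.
\end{definition}

\begin{lemma}\label{lempurity}
Let $x$ be a point of a subvariety $Z$, with Newton polygon $\xi$.
\begin{enumerate}
\item[(a)] If $\xi\ne\nu(Z)$, there is a subvariety $Z'\subsetneq Z$ through $x$ with $e(Z')\le e(Z)$.
\item[(b)] If $\xi\preceq\nu'\preceq\nu(Z)$, there is a subvariety $Z'\subseteq Z$ through $x$ with $\nu(Z')\preceq\nu'$ and $e(Z')\le e(Z)-(f(\nu')-f(Z'))$.
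\end{enumerate}
\end{lemma}

\begin{proof}
We use Yang's refinement \cite{yang} of the de Jong--Oort purity theorem: if a breakpoint of $\nu(Z)$ is not on $\xi$, then $x$ lies on a divisor of $Z$ whose generic Newton polygon misses this breakpoint. Part (a) follows.

For (b), pass repeatedly to such divisors, each time removing a breakpoint with abscissa at most $g$ which lies strictly below $\nu'$. We stop at some $Z'$ with $\nu(Z')\preceq\nu'$. The removed points are distinct elements of $\Delta(\nu(Z))\smallsetminus\Delta(\nu')$, so $\dim Z'\ge\dim\caln_{\nu'}-e(Z)$. Finally, $\Delta(\nu')\smallsetminus\Delta(\nu(Z'))$ contains the points $(a,0)$ with $f(Z')<a\le f(\nu')$.
\end{proof}

\subsection{Igusa varieties}\label{subsecigusa}

Fix $1\le j<g$ and put $s=g-j$. Let $E$ be the $p$-divisible group of a supersingular elliptic curve, let $D=\End(E)\otimes\rat=D_{1/2}$, and let $T=\integ_p^j$. Give
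\[
X=(T\otimes\rat_p/\integ_p)\times E^s\times\Hom(T,\mu_{p^\infty})
\]
the product polarization, and write $\dagger$ for adjoints. We view $v\in D^s$ as a quasi-homomorphism $E\to E^s$. The hermitian form $v'^\dagger v$ on $D^s$ has Witt index $\lfloor s/2\rfloor$, and its unitary group $H$ is an inner form of $\Sp_{2s}(\rat_p)$. Put $J=\gl(T)\times H$, and let $J_0\subset J$ be the compact open subgroup of automorphisms of $X$.

Let $C\subset\caln_{\nu_j}$ be the central leaf of $X$; its dimension is $js+j(j+1)/2$. Its closure in $\cala_g$ is not complete, since $C$ contains products of elliptic curves in which an ordinary factor degenerates.

The Igusa variety $\Ig$ classifies points $A$ of $C$ with a polarized isomorphism $A[p^\infty]\to X$. It is a perfect scheme, and a pro-\'etale $J_0$-torsor over the perfection of $C$. One may equally take $A$ up to $p$-power isogeny and $A[p^\infty]\to X$ to be a quasi-isogeny. So the polarized self-quasi-isogenies of $X_S$ act on $\Ig(S)$, and two $S$-points have the same image in $C$ exactly when they differ by an automorphism of $X_S$. In particular $J$ acts on $\Ig$. For these facts and those in the next two paragraphs see \cite[\S\S4.2--4.3]{cs}, together with \cite{rz}, \cite{lioort} and \cite{dvh}.

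\emph{The product structure.} Let $\calm$ be the reduced Rapoport--Zink space of principally polarized $p$-divisible groups with a polarized quasi-isogeny to $E^s$. Its components are projective, of dimension $\dim\caln_{\nu_j}-\dim C$. The group $J$ acts on $\calm$ through $H$, and there is a $J_0$-stable finite union $B$ of components with $HB=\calm$. Modifying an abelian variety in slope $1/2$ gives a morphism
\[
\pi:\Ig\times\calm\to\cala_g,\qquad \pi(hy,hx)=\pi(y,x)\quad(h\in J),
\]
with image $\caln_{\nu_j}$. For a geometric point $y$, the map $\pi(y,\cdot)$ is unramified.

\emph{The local structure.} Let $\Omega\supseteq k$ be algebraically closed, and let $R$ be the valuation ring of a completed algebraic closure of $\Omega(\!(t)\!)$. Let $U$ be the group of polarized self-quasi-isogenies of $X$ over $R/\varpi$ which are unipotent for the slope filtration. It is independent of the pseudo-uniformizer $\varpi$. It acts on $\Ig(R)$ without changing the reduction of a point. Its elements have the form
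\[
u=\exp(\sigma-\sigma^\dagger+\tau),\qquad
\sigma\in\Hom(T,E^s(R)),\quad
\tau\in\Sym^2(T^\vee)\otimes\widehat{\mathbb G}_m(R).
\]
Here $E(R)$ and $\widehat{\mathbb G}_m(R)$ are the points of the formal groups, and are $\rat_p$-vector spaces. Such a point is a quasi-homomorphism from $\rat_p/\integ_p$, and is a true homomorphism over $R/\varpi$ when it vanishes modulo $\varpi$. The map $u\mapsto\sigma(u)$ is a homomorphism with central kernel. For $y\in\Ig(\Omega)$, the $R$-points of the completion $\widehat C_y$ of $C_\Omega$ are the images of the points $uy$. The coordinate $\sigma$ comes from a morphism
\begin{equation}\label{eqsigma}
\sigma:\widehat C_y\to\Hom(T,E^s).
\end{equation}
Up to sign, this is the extension class of $A[p^\infty]$ modulo its multiplicative part. Its fiber over zero is a Serre--Tate torus, with coordinate $\tau$.

\subsection{Monodromy}\label{subsecmono}

Let $Y$ be a subvariety of $C$, with smooth locus $Y^\circ$, and let $\eta\in\Ig$ lie over its generic point. Let $\Gamma$ be the stabilizer of $\eta$ in $J$. Then $\Gamma\cap J_0$ is the joint monodromy group of the slopes of $A[p^\infty]$ over $Y$, in the sense of \cite{achternorman}.

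Let $M=M_0\oplus M_{1/2}\oplus M_1$ be the isocrystal of $X$. Over the component of $\Ig\times_CY^\circ$ which contains $\eta$, the crystalline cohomology of the universal abelian scheme is identified with $M$. Let $G\subseteq\Sp(M)$ be the monodromy group of the corresponding overconvergent isocrystal on $Y^\circ$, taken without its Frobenius structure.

\begin{theorem}\label{thparab}
The group $G$ is reductive and normalized by Frobenius, and its identity component does not change on a generically finite cover of $Y$. The monodromy group of the underlying convergent isocrystal is the stabilizer in $G$ of the slope filtration. The image of this stabilizer in $\prod_t\gl(M_t)$ is the Zariski closure of $\Gamma\cap J_0$.
\end{theorem}

Reductivity follows from the theory of weights \cite{abecaro}. The second assertion is \cite[Theorem 1.1.1]{daddezio}. For the third see \cite{crew} and \cite[\S3]{vhx}.

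It follows that $\frg=\Lie G$ is a sub-isocrystal of $\frsp(M)$. It is therefore graded by slope, $\frg=\bigoplus\frg_t$, and $\dim\frg_t=\dim\frg_{-t}$.

\section{A special case}

In this section we show that a complete subvariety of small codimension cannot contain much of a stratum $\caln_{\nu_j}$ with $j\ge1$.

\begin{lemma}\label{lembasic}
Let $W\subset\cala_g$ be a subvariety of codimension $c$, and let $Z\subseteq W$ be a subvariety with $\nu(Z)=\nu_j$, where $1\le j<g$. Put
\[
s=g-j,\qquad e=e(Z),\qquad b=\frac{e+\min\{e,\,j(j+1)/2\}}{j},
\]
and suppose that
\begin{equation}\label{eqbasic}
b<g/2,\qquad s\ge b+5,\qquad s^2>4c+(\lfloor b\rfloor+1)^2 .
\end{equation}
Then $W$ is not complete.
\end{lemma}

Let $\Sigma$ be the set of $y\in\Ig$ such that $\pi(y,B)$ meets $W$. It is closed and $J_0$-stable, so it is the preimage of a closed subset of $C$. Let $Y$ be a component of that subset of \emph{maximal} dimension. A geometric generic point of $Z$ has the form $\pi(y,x)$ with $x\in B$, so
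\begin{equation}\label{eqdimy}
\dim Y\ge\dim Z-\dim B=\dim C-e .
\end{equation}
Attach $\eta$, $\Gamma$ and $G$ to $Y$ as in Section \ref{subsecmono}, and let $A$ be the abelian variety at a geometric point over $\eta$.

We find a big factor $A'$ of $A$ in Section \ref{subsecfactor}. In Section \ref{subsecunbounded} we show that $\Gamma$ contains the full slope $1/2$ group of $A'$. In Section \ref{subsecrigid} we deduce that $A'$ degenerates.

\subsection{A big factor}\label{subsecfactor}

\begin{lemma}\label{lemdim}
$\dim Y\le\dim\frg_1+\frac12\dim\frg_{1/2}$.
\end{lemma}

\begin{proof}
Let $\widetilde Y$ be the component of $\Ig\times_CY^\circ$ containing $\eta$. The $G$-invariants in a tensor power of $M$ extend to horizontal sections over $Y^\circ$, which span a constant sub-$F$-isocrystal. A morphism of constant $F$-isocrystals on the integral perfect scheme $\widetilde Y$ is constant. So these sections are constant in the trivialization over $\widetilde Y$.

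Choose $y\in\widetilde Y(k)$. An $R$-point of $\widehat Y_y$ lifts to a point $uy\in\widetilde Y(R)$. Choose $\varpi$ so that $u$ is an automorphism over $R/\varpi$. Then $y$ and $uy$ are two trivializations at one $R/\varpi$-point of $Y^\circ$. Hence the Dieudonn\'e realization of $u$ over $A_{\rm cris}(R/\varpi)[1/p]$ fixes all $G$-invariant tensors. Since $G$ is reductive, this realization lies in $G$, and the components of its logarithm lie in the graded pieces of $\frg$.

The two relevant pieces are sub-isocrystals. They correspond to a $p$-divisible subgroup of $\Hom(T,E^s)$ of dimension $\frac12\dim\frg_{1/2}$, and to a subtorus of the Serre--Tate torus of dimension $\dim\frg_1$. The Dieudonn\'e functor over $R/\varpi$ is faithful up to isogeny \cite[Theorem A]{sw}, so these groups contain $\sigma(u)$ and $\tau(u)$. Thus \eqref{eqsigma} maps $\widehat Y_y$ into the first group, and the reduced fiber over zero lies in the second.
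\end{proof}

\begin{lemma}\label{lemfactor}
There is an isogeny $A\sim A'\times A''$, inducing an orthogonal decomposition $M=M'\oplus M''$, such that $\Sp(M')\subseteq G$. The factor $A'$ is simple, has positive $p$-rank, and has dimension $m\ge g-b>g/2$.
\end{lemma}

\begin{proof}
Let $x\in\frsp(M)$ act on $M_t$ by $t-\frac12$, so that $\operatorname{tr}_M(x^2)=j/2$. Let $e_t$ be the codimension of $\frg_t$ in $\frsp(M)_t$. The latter has dimension $j(j+1)/2$ for $t=1$, and $2js$ for $t=1/2$. By \eqref{eqdimy} and Lemma \ref{lemdim}, $e_1+\frac12e_{1/2}\le e$. Therefore
\[
\operatorname{tr}_{\frg}\big((\operatorname{ad}x)^2\big)=j(g+1)-2e_1-\tfrac12e_{1/2}\ge j(g+1-b).
\]
Over an algebraic closure write $x=x_0+\sum_{i\ge1}x_i$, where the $x_i$ lie in the simple factors $\frg^{(i)}$ of $\frg$ and $x_0$ centralizes $\frg$. These elements have rational eigenvalues and are orthogonal for the trace form. So $\sum_{i\ge1}\operatorname{tr}_M(x_i^2)\le j/2$. Let $h_i^\vee$ be the dual Coxeter number of $\frg^{(i)}$, and $I_i$ the Dynkin index of its representation $M$. Then
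\[
\operatorname{tr}_{\frg}\big((\operatorname{ad}x)^2\big)=\sum_{i\ge1}\frac{2h_i^\vee}{I_i}\operatorname{tr}_M(x_i^2).
\]
Hence some $i$ with $x_i\ne0$ has $h_i^\vee/I_i\ge g+1-b>(g+1)/2$.

A simple Lie algebra with a faithful symplectic representation of dimension $2g$ has $h^\vee\le g+1$. Indeed, such a representation has dimension at least $2n$ for $\mathfrak{sl}_n$ ($n\ge3$), $\mathfrak{so}_n$ ($n\ge7$) and $\frsp_{2n}$, and at least $14$, $52$, $54$, $56$ and $496$ in the five exceptional types. So $I_i=1$. Apart from trivial summands, the only self-dual representations of index one are the standard representations of the $\frsp_{2m}$ \cite{dynkin}. Thus $\frg^{(i)}=\frsp(M')$ for a nondegenerate subspace $M'$ of dimension $2m$, and $m+1=h_i^\vee\ge g+1-b$. Since $x_i\ne0$, slope zero occurs in $M'$.

As $2m>g$, the subspace $M'$ is unique. So it defines a direct summand of the $F$-isocrystal, and this summand descends to a model of $Y$ over a finite field. By the full faithfulness of the Dieudonn\'e functor \cite{dejongdieu} and de Jong's form of the Tate conjecture \cite[Theorem 2.6]{dejongtate}, the projector $\varepsilon$ onto $M'$ lies in $\End(A)\otimes\rat_p$. Every endomorphism of $A$ commutes with $\frsp(M')$, and so acts on $M'$ by a scalar. Therefore $\varepsilon$ is a primitive central idempotent of $\End(A)\otimes\bar\rat$. Its Galois conjugates are mutually orthogonal, and all have trace $2m>g$. So $\varepsilon$ is rational, and it cuts out a simple factor $A'$.
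\end{proof}

\subsection{From large monodromy to a noncompact group}\label{subsecunbounded}

Lemma \ref{lemfactor} gives an orthogonal decomposition $D^s=D^{s'}\oplus D^{s''}$ with $s'\ge s-\lfloor b\rfloor\ge5$. Let $H'\subseteq H$ be the unitary group of the first summand.

Put $r=\lfloor s'/2\rfloor$. Then $s-2r\le\lfloor b\rfloor+1$, so \eqref{eqbasic} gives
\begin{equation}\label{eqr}
r(s-r)=\tfrac14\big(s^2-(s-2r)^2\big)>c .
\end{equation}
A maximal isotropic flag in $D^{s'}$ gives isotropic sub-isocrystals $S_1\subset\dots\subset S_r$ of the covariant isocrystal of $E^s$, with $S_i$ of rank $2i$. Let $y\in\Ig(\Omega)$ lie over $\eta$. A point $x\in\calm(\Omega)$ is a self-dual Dieudonn\'e lattice $\Lambda_x$. Let $v_i(x)$ be the length of $\Lambda_x\cap S_i$ relative to a fixed lattice in $S_i$. Each $v_i$ can only increase under specialization. Let $\calz\subseteq\calm_\Omega$ be the preimage of $W$ under $\pi(y,\cdot)$; it is closed and nonempty.

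\begin{sublemma}\label{lemunbounded}
The function $v_1+\dots+v_r$ is not bounded above on $\calz$.
\end{sublemma}

\begin{proof}
Suppose that it attains its maximum at $x$. Let $\mathcal S$ be the set of Dieudonn\'e lattices in $\calm(\Omega)$ with the same associated graded as $\Lambda_x$ for the flag
\[
S_1\subset\dots\subset S_r\subseteq S_r^\perp\subset\dots\subset S_1^\perp .
\]
We claim that $\mathcal S$ has pure dimension $r(s-r)$.

Split the flag by sub-isocrystals, compatibly with the polarization. Let $\Lambda$ be the split lattice with the given associated graded. Let $N$ be the group of $W(\Omega)[1/p]$-points of the unipotent radical of the stabilizer of the flag. Let $N_0\subset N$ be the stabilizer of $\Lambda$, and put $\varphi(n)=FnF^{-1}$. By the Iwasawa decomposition, $\mathcal S$ consists of those $n\Lambda$, $n\in N$, for which
\[
p\Lambda\subseteq n^{-1}\varphi(n)F\Lambda\subseteq\Lambda .
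\]
The Lagrangian subspaces of $\Lambda/p\Lambda$ with the same associated graded as $F\Lambda/p\Lambda$ form a single $N_0$-orbit. So the condition says that $n^{-1}\varphi(n)\in N_0\varphi(N_0)$. Such a Lagrangian meets each of the rank two pieces coming from the $S_i/S_{i-1}$ in a line. Hence the orbit, which is $N_0\varphi(N_0)/\varphi(N_0)$, has dimension
\[
(s-1)+(s-3)+\dots+(s-2r+1)=r(s-r).
\]
Because the isocrystal is isoclinic, $\varphi$ is the Frobenius of a unipotent group over $\rat_p$. We may therefore work in a large $\varphi$-stable bounded subgroup of $N$, modulo a small $\varphi$-stable normal subgroup. This is a connected perfect algebraic group, on which the Lang map $n\mapsto n^{-1}\varphi(n)$ is finite \'etale. Taking the preimage of $N_0\varphi(N_0)$ and dividing by $N_0$ proves the claim.

Since $\cala_g$ is smooth, $\mathcal S\cap\calz$ has dimension at least $r(s-r)-c$ at $x$. By \eqref{eqr} it contains a curve, whose closure is a complete curve in $\calz$. By semicontinuity and the choice of $x$, every $v_i$ is constant on this complete curve. So, on its normalization, the flag is induced by $p$-divisible subgroups of the universal $p$-divisible group. The successive quotients are constant, since they are generically constant points of Rapoport--Zink spaces. Hence $\omega$ has degree zero on the curve. This is impossible, because $\omega$ is ample and $\pi(y,\cdot)$ is unramified.
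\end{proof}

\begin{lemma}\label{lemnoncompact}
$H'\subseteq\Gamma$.
\end{lemma}

\begin{proof}
By Theorem \ref{thparab} and Lemma \ref{lemfactor}, the Zariski closure of the $p$-adic Lie group $\Gamma\cap J_0$ contains $H'$. A linear Lie algebra and its algebraic hull have the same derived algebra \cite[II.7.9]{borel}, and $\Lie H'$ is perfect. So $\Gamma\cap H'$ is open in $H'$; in particular $A'$ has large monodromy in slope $1/2$.

An element of $\Gamma$ is induced by a quasi-isogeny between $A$ and its conjugate by a field automorphism. It preserves $A'$, the only simple factor of dimension greater than $g/2$. Thus $\Gamma$ preserves the decomposition of $D^s$. Let $\Gamma'$ be its projection to $H'$.

Let $x\in\calz(\Omega)$, and choose $h\in H$ with $hx\in B$. Then $\pi(hy,hx)\in W$, so $h\eta\in\Sigma$. The residue fields of $\eta$ and $h\eta$ have the same transcendence degree. By the maximality of $\dim Y$, the point $h\eta$ lies over a generic point of the image of $\Sigma$ in $C$. Such points form finitely many $J_0$-orbits. Hence $h$ lies in a fixed finite union of double cosets $J_0h_i\Gamma$, and
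\[
\calz\subseteq\bigcup_i\Gamma h_i^{-1}B .
\]
The $S_i$ lie in the first summand. So if $\Gamma'$ were bounded, the $v_i$ would be bounded above on $\calz$, contrary to Sublemma \ref{lemunbounded}.

Thus $\Gamma'$ is open and unbounded. The group $H'$ is simply connected, almost simple and isotropic. So its proper open subgroups are compact \cite{prasad}, and its proper normal subgroups are central \cite[Chapter 7]{pr}. The first fact gives $\Gamma'=H'$. The second gives $\Gamma\cap H'=H'$, since $\Gamma'$ normalizes $\Gamma\cap H'$.
\end{proof}

\subsection{Rigidity}\label{subsecrigid}

The next lemma concerns an arbitrary subvariety of $C$. We will apply it to the factor $A'$.

\begin{lemma}\label{lemrigid}
In the setting of Section \ref{subsecmono}, suppose that $s\ge5$, that $G=\Sp(M)$, and that $H\subseteq\Gamma$. Then $Y=C$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $\eta$. It is perfect, and $H$ acts on it. Take $\Omega=\bar\kappa$, and let $\caly\subset\Ig(R)$ be the set of points given by $k$-embeddings $\kappa\to R$. This set is stable under $H$. For $y\in\caly$ and $u\in U$, the point $uy$ lies in $\caly$ if and only if its image in $C$ lies in $Y$.

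Put $P=\Hom(T,E)=\spf k[\![z_1,\dots,z_j]\!]$. For a nonzero isotropic $v\in D^s$ and $a\in P(R)$, let
\[
u_v(a)=1+va-(va)^\dagger\in U .
\]

\emph{Step 1. Let $v,v'$ be isotropic with $v'^\dagger v=1$. If $y$ and $uy$ lie in $\caly$, then so does $u_v(a)y$, where $a=v'^\dagger\sigma(u)$.}

After rescaling $v$ and $v'$ we may assume that $v$ is integral. Then the action of $u_v$ on $\eta$ descends to a morphism $P_\kappa\to C_\kappa$. Let $I\subseteq\kappa[\![z]\!]$ be the ideal of the preimage of $Y_\kappa$, and choose $q$ with $(\sqrt I)^q\subseteq I$. For $\phi\in\kappa[\![z]\!]$, let $\phi^y$ be obtained by applying $y$ to the coefficients. Thus $u_v(a)y\in\caly$ exactly when $\phi^y(a)=0$ for all $\phi\in I$.

Let $h\in H$ multiply $v$ by $p$ and $v'$ by $p^{-1}$, and fix their orthogonal complement. Write $u=w\,u_v(a)$, so that $v'^\dagger\sigma(w)=0$. Put $y_n=h^{-n}y$ and $w_n=h^{-n}wh^n$ for $n\ge0$. Then
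\[
w_n\,u_v(p^{-n}a)\,y_n=h^{-n}uy\in\caly .
\]
The entries of $w_n^{\pm1}$ are polynomials in $p^n$ with fixed coefficients. So there is a single $\varpi$ such that every $w_n$ is an automorphism over $R/\varpi$. The image of $u_v(p^{-n}a)y_n$ in $C(R/\varpi)$ therefore lies in $Y$, and
\begin{equation}\label{eqloj}
|\psi^{y_n}(p^{-n}a)|\le|\varpi|^{1/q}\qquad\text{for all }\psi\in\sqrt I .
\end{equation}

Now let $\phi\in I$. Multiplication by $p^n$ on $P$ factors through the $2n$-th power of Frobenius, and $y_n$ differs from $y$ by an automorphism of the perfect field $\kappa$. So there is $\psi_n\in\kappa[\![z]\!]$, independent of $y$, with
\[
\phi^y(p^na')=\psi_n^{y_n}(a')^{p^{2n}}\qquad(y\in\caly,\ a'\in P(R)).
\]
If $u_v(a')y_n\in\caly$, then applying $h^n$ gives $u_v(p^na')y\in\caly$, and so $\psi_n^{y_n}(a')=0$. Thus $\psi_n$ vanishes at every $R$-point of the zero locus of $I$, and $\psi_n\in\sqrt I$. By \eqref{eqloj}, $|\phi^y(a)|\le|\varpi|^{p^{2n}/q}$ for all $n$. Hence $\phi^y(a)=0$.

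\emph{Step 2. For $y\in\caly$, the set $Q(y)=\{a\in P(R):u_v(a)y\in\caly\}$ is independent of $v$, and is a $D$-subspace.}

Let $v_1,v_2$ be linearly independent isotropic vectors, and let $d\in D$. There is an isotropic $v'$ with $v'^\dagger v_2=1$ and $v'^\dagger v_1=d$. To see this, solve the two linear equations inside a nondegenerate subspace of dimension at most four containing $v_1$ and $v_2$. Then correct the solution by a vector in the orthogonal complement, on which the form takes every value in $\rat_p$.

Step 1, applied to $u=u_{v_1}(a)$, shows that $u_{v_2}(da)y\in\caly$ whenever $u_{v_1}(a)y\in\caly$. So $Q(y)$ is independent of $v$ and stable under $D$. Let $a\in Q(y)$, put $y'=u_{v_1}(a)y$, and let $a'\in Q(y')$. Step 1, applied to $u=u_{v_2}(a')u_{v_1}(a)$, gives $a'+da\in Q(y)$. With $d=0$ we get $Q(y')\subseteq Q(y)$, and by symmetry these sets are equal. With $d=1$ we see that $Q(y)$ is closed under addition.

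\emph{Step 3. $Q(y)=P(R)$ for all $y\in\caly$.}

It suffices to treat the point $y$ given by $\kappa\subset\Omega\subset R$, since the claim for this point says that $I=0$. By Step 2, the reduced zero locus of $I$ in $P_\Omega$ is a $p$-divisible subgroup stable under $\End(E)$. It therefore equals $\Hom(T/T',E)$ for a direct summand $T'$ of $T$. Isotropic vectors span $D^s$, so by Step 1 the extension class \eqref{eqsigma} kills $T'$ at every point of $\widehat Y_y$.

Let $X_1$ be the quotient of $A[p^\infty]$ by its multiplicative part. We have shown that the points of $T'\otimes\rat_p/\integ_p$ lift to $X_1$ over $\widehat Y_y$. The fraction field of the coordinate ring of $\widehat Y_y$ is separable over $k(Y)$, so these lifts are defined over the separable closure of $k(Y)$. If $T'\ne0$, then $X_1$ has a nonzero \'etale $p$-divisible subgroup over $k(Y)$, and hence over $Y^\circ$ \cite{dejongtate}. The convergent isocrystal of $X_1$, with fiber $M_0\oplus M_{1/2}$, then has a nonzero unit-root quotient. But by Theorem \ref{thparab} the convergent monodromy group is the full stabilizer of $M_0$ in $\Sp(M)$, and its only nonzero proper invariant subspace in $M_0\oplus M_{1/2}$ is $M_0$. So $T'=0$.

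\emph{Step 4.} By Step 3, all $u_v(a)$ preserve $\caly$. These elements generate $U$. Indeed, they generate its image under $\sigma$. If $v'^\dagger v=1$, the commutator of $u_v(t\otimes\alpha)$ and $u_{v'}(t'\otimes\alpha')$ is central, with $\tau=\pm(t\otimes t'+t'\otimes t)\otimes\alpha'^\dagger\alpha$; here $t,t'\in T^\vee$ and $\alpha,\alpha'\in E(R)$. For $\alpha\ne0$ the map $\alpha'\mapsto\alpha'^\dagger\alpha$ is onto $\widehat{\mathbb G}_m(R)$, as one sees by taking sections in the sequence $0\to\mathcal O\to\mathcal O(1/2)\to\mathcal O(1)\to0$ on the Fargues--Fontaine curve \cite{ff}.

So every $R$-point of $\widehat C_y$ lies in $Y$. Since $C$ is irreducible, $Y=C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lembasic}]
The factor $A'$ has dimension $m$ and positive $p$-rank $m-s'$. Let $C'\subset\cala_m$ and $\Ig'$ be the corresponding leaf and Igusa variety. The polarization and trivialization of $A$ restrict to $A'$. Remove the prime-to-$p$ part of the degree of the polarization by an isogeny, and choose a level structure. This gives a point $\eta'$ of $\Ig'$, up to finitely many choices.

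By Lemma \ref{lemnoncompact}, $H'$ permutes the resulting finite set of points. It has no proper subgroup of finite index, so it fixes $\eta'$. By Lemma \ref{lemfactor}, the closure of the image of $\eta'$ in $C'$ has monodromy group $\Sp(M')$. By Lemma \ref{lemrigid}, $\eta'$ lies over the generic point of $C'$.

The closure of $C'$ is not complete. So $A'$ fails to have potentially good reduction at some discrete valuation, trivial on $k$, of a field of definition. The same is then true of every abelian variety isogenous to $A$. Since $\eta\in\Sigma$, one of these is a point of $W$. Hence $W$ is not complete.
\end{proof}

\section{Main result}

To apply Lemma \ref{lembasic} we must specialize inside $W$ while keeping the $p$-rank positive. Lemmas \ref{lemterminal} and \ref{lemsmall} describe where such a process can stop, and Lemma \ref{lemnumerical} records the two cases of Lemma \ref{lembasic} that we need.

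\begin{definition}
A subvariety $Z\subset\cala_g$ is \emph{terminal} if it is complete, $f(Z)\ge1$, and every point of $Z$ outside $V_0$ has Newton polygon $\nu(Z)$.
\end{definition}

By Lemma \ref{lempurity}(a), every complete subvariety $Z$ with $f(Z)\ge1$ contains a terminal subvariety of defect at most $e(Z)$.

\begin{lemma}\label{lemterminal}
Let $Z$ be terminal, with polygon $\nu$ and $p$-rank $f$. Then
\[
\ell(\nu)-e(Z)\le2g-f+1 .
\]
If $f=1<g$, then moreover $\ell(\nu)-e(Z)\le2g(1-\lambda_2)$.
\end{lemma}

\begin{proof}
By the product structure of $\caln_\nu$, a geometric generic point of $Z$ is isogenous to a geometric generic point of a subvariety $Y$ of a central leaf, with $\dim Y\ge\ell(\nu)-e(Z)$. Isogenous abelian varieties have good reduction at the same valuations, and their reductions are isogenous. So the closure $\bar Y$ of $Y$ in $\cala_g$ is complete, and each of its points is isogenous to a point of $Z$. The leaf is closed in $\caln_\nu$, so no point of $\bar Y\smallsetminus Y$ has polygon $\nu$. Hence $\bar Y\smallsetminus Y\subseteq V_0$, and Lemma \ref{lemapp} applies.
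\end{proof}

\begin{lemma}\label{lemsmall}
Let $g\ge4$. If $Z$ is terminal and $e(Z)<g/2-1$, then $\nu(Z)$ is $\nu_1$ or $\nu_2$.
\end{lemma}

\begin{proof}
Write $\nu$, $f$ and $e$ for the invariants of $Z$. We use Lemma \ref{lemterminal} in each case. If $f\ge3$, then $\ell(\nu)\ge\ell(\nu_3)=3g-3$, and so $e\ge g-1$. If $f=2$ and $\nu\ne\nu_2$, then \eqref{eqcheb} gives $\ell(\nu)\ge2g-1+(g-1)/2$, and so $e\ge(g-1)/2$.

Suppose that $f=1$ and $\nu\ne\nu_1$. Let the slope $\lambda_2$ occur $n$ times, and put $t=1-2\lambda_2$. Then $3\le n\le g-1$, and $nt$ is a positive integer. We have $\ell(\nu)\ge g+nt\,(g-\frac{n+1}2)$, while $2g(1-\lambda_2)=g+gt$. Therefore
\[
e\ge nt\Big(g-\frac{n+1}2-\frac gn\Big).
\]
The expression in parentheses is concave in $n$, and exceeds $(g-3)/2$ at $n=3$ and at $n=g-1$. Since $e$ is an integer, $e\ge g/2-1$.
\end{proof}

From now on $W$ is a complete subvariety whose codimension $c$ satisfies \eqref{eqhyp}. By van der Geer's bound $c\ge g$, so $g\ge43$; also $c<3g/2$. Put
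\[
s_0=\lfloor2\sqrt{c+9}\rfloor+1,
\]
so that $s_0\ge15$ and $s_0^2>4c+36$.

\begin{lemma}\label{lemnumerical}
There is no subvariety $Z\subseteq W$ with $\nu(Z)=\nu_j$ such that either
\begin{enumerate}
\item[(a)] $1\le j\le2$ and $e(Z)<g/2-1$; or
\item[(b)] $6\le j\le g-s_0$ and $e(Z)\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We verify \eqref{eqbasic}. In case (a) we have $b<g/2$ and $s\ge g-2\ge b+5$. Moreover $(g-2)^2>6g+(g/2+1)^2$, and $6g>4c$.

In case (b) we have $b\le2c/j<3g/j\le g/2$. If $j\ge g/2$, then $b<6$, and the remaining conditions follow from $s\ge s_0$. If $6\le j<g/2$, then $j+3g/j\le g/2+6$. So $s-b>g/2-6\ge5$, and
\[
s^2-(b+1)^2>\Big(\frac g2-7\Big)\frac g2\ge6g>4c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Suppose that $f(W)\ge1$. Choose a terminal subvariety of $W$ of defect at most $c$. Let $x$ be one of its points outside $V_0$, with Newton polygon $\xi$. By \eqref{eqcheb} and Lemma \ref{lemterminal},
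\[
g+(\delta(\xi)-1)\frac g2\le\ell(\xi)\le2g+c<\frac{7g}2 .
\]
So $\delta(\xi)\le5$, and by \eqref{eqdelta} we have $\xi\preceq\nu_j$ for every $j\ge5$.

Consider the subvarieties $Z\subseteq W$ through $x$ such that
\begin{equation}\label{eqinv}
e(Z)\le c,\qquad e(Z)-f(Z)\le c-g+\min\{g-f(Z),\,s_0\}.
\end{equation}
The variety $W$ is one of these, because $\caln_{\nu(W)}$ has codimension at least $g-f(W)$. Choose such a $Z$ of minimal dimension, and put $f=f(Z)$. Since $x\in Z$, we have $f\ge1$. We claim that $f\le5$. Assume instead that $f\ge6$.

If $\nu(Z)\ne\nu_f$, apply Lemma \ref{lempurity}(b) with $\nu'=\nu_f$. This gives $Z'\subsetneq Z$ through $x$ with $e(Z')\le e(Z)$ and $e(Z')-f(Z')\le e(Z)-f$. So $Z'$ satisfies \eqref{eqinv}.

If $\nu(Z)=\nu_f$, then $g-f<s_0$ by Lemma \ref{lemnumerical}(b). Apply Lemma \ref{lempurity}(b) with $\nu'=\nu_{f-1}$. This gives $Z'\subsetneq Z$ through $x$ with $e(Z')\le e(Z)$ and $e(Z')-f(Z')\le e(Z)-f+1$. The minimum in \eqref{eqinv} increases by at least one, so again $Z'$ satisfies \eqref{eqinv}.

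Both cases contradict the minimality of $Z$, and so $f\le5$. By \eqref{eqinv} and \eqref{eqhyp},
\[
e(Z)\le5+c-g+s_0<g/2-1 .
\]
Thus $Z$ contains a terminal subvariety of defect less than $g/2-1$. By Lemma \ref{lemsmall} its Newton polygon is $\nu_1$ or $\nu_2$. This contradicts Lemma \ref{lemnumerical}(a).
\end{proof}

\appendix

\section{Degrees of isogeny correspondences}

We show that a complete family which leaves its central leaf only by entering $V_0$ has small dimension. The proof compares two estimates for the growth of its degree under $p$-power isogenies.

\begin{lemma}\label{lemapp}
Let $C\subset\cala_g$ be any central leaf of $p$-rank $f\ge1$, and let $Y$ be a subvariety of $C$. Suppose that the closure $\bar Y$ of $Y$ in $\cala_g$ is complete, and that $\bar Y\smallsetminus Y\subseteq V_0$. Then $\dim Y\le2g-f+1$. If $f=1<g$, then $\dim Y\le2g(1-\lambda_2)$.
\end{lemma}

\begin{proof}
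Put $\rho=1/(1-\lambda_2)$ if $f=1<g$, and $\rho=1$ otherwise. We must show that $\rho\dim Y\le2g-f+1$. Below, the $c_i$ are positive constants which depend only on $C$ and $Y$.

\emph{The correspondence.} Let $\alpha:C_n\to C$ be the finite \'etale cover which classifies subgroups $\Phi\subset A$ locally isomorphic to $\mu_{p^n}$. Its degree is $N_n=\#\mathbb P^{f-1}(\integ/p^n)$. Given $(A,\Phi)$, put $B=A/\Phi$. The dual isogeny $B^t\to A$ is \'etale, so $\Phi$ lifts uniquely to $B^t$. The lift is maximal isotropic for the induced polarization $B^t\to A\to B$. So $A_n=B^t/\Phi$ is principally polarized. Its local-local part is that of $A$, and we obtain a second map $\beta:C_n\to C$.

Every geometric fiber of $\beta$ has length at most
\begin{equation}\label{eqdegbeta}
N_n\,p^{n(2g-f+1)} .
\end{equation}
Indeed, a point of the fiber over $A_n$ is determined by two data. The first is the kernel $K$ of $A_n\to B$, which is \'etale and cyclic of order $p^n$. There are $N_n$ choices for its image in the \'etale quotient of $A_n[p^n]$, and the lifts of each are parametrized by the connected part of $A_n[p^n]$, of order $p^{n(2g-f)}$. The second is the kernel of $B^t\to A$. It splits $\ker(B^t\to B)$, an extension of $K$ by its Cartier dual, and the splittings form a scheme of rank at most $p^n$.

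\emph{Heights.} Consider a map from a smooth curve to $C_n$. Because of the level structure, $A$ extends to a semi-abelian scheme over the complete curve. Let $\hgt(A)$ be the degree of $\omega$; dual abelian varieties have the same height \cite{faltingschai}. A multiplicative subgroup $\Psi$ of order $p$ determines a line subbundle $\call$ of the Lie algebra. The $p$-operation $\call^{\otimes p}\to\call$ is nonzero; let $d(A,\Psi)=(1-p)\deg\call\ge0$ be the degree of its divisor. The exact sequence
\[
0\to\call\to\Lie A\to\Lie(A/\Psi)\to\call^{\otimes p}\to0
\]
gives the familiar formula $\hgt(A/\Psi)=\hgt(A)+d(A,\Psi)$; compare \cite{rossler}. A Frobenius twist multiplies $d$ by $p$. An isogeny which is injective on $\Psi$ induces a nonzero map on the bundles $\call$, and so does not increase $d$.

Let $A_i$ be obtained from $(A,\Phi[p^i])$ by the construction above, and let $\Psi_i\subset A_i$ be the subgroup of order $p$ induced by $\Phi[p^{i+1}]$. Then $A_{i+1}$ is obtained from $(A_i,\Psi_i)$ by the same construction. Hence $\hgt(A_{i+1})\ge\hgt(A_i)+d(A_i,\Psi_i)$. In particular
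\begin{equation}\label{eqh1}
\hgt(A_n)\ge\hgt(A).
\end{equation}

Compose the polarized quasi-isogeny $A_i\to A$ with $p^{i-m}F^m:A\to A^{(p^m)}$. The result is an isomorphism on the multiplicative factor containing $\Psi_i$. For $m=i$ it is an isogeny. If $f=1<g$, it is $p^{2i-m}$ times an isomorphism on the \'etale part, and is $p^{i-m}F^m$ on the local-local part. On the latter, $F^m$ is divisible by $p^{\lambda_2m-O(1)}$. So in all cases we get an isogeny for some $m\ge\rho i-O(1)$, and therefore
\[
\hgt(A_n)\ge d(A_{n-1},\Psi_{n-1})\ge c_1p^{\rho n}\,d(A,\Psi_0).
\]

Now we use the hypothesis on $Y$. In the projectivized Lie algebra over $\bar Y$, take the closure of the locus of the lines $\Lie\Psi_0$, and normalize it. On this complete scheme the $p$-operation is a section of $\call^{\otimes(1-p)}$. It is generically nonzero, and it vanishes at every point over $\bar Y\smallsetminus Y$, since the $p$-rank there is zero. On the other hand, $\omega$ is torsion on $C$, because $A[p]$ becomes constant on a finite cover \cite[Theorem 1.3]{oortfol}. So a power of $\omega$ is represented by a divisor lying over $\bar Y\smallsetminus Y$. This divisor is bounded above by a multiple of the divisor of the $p$-operation. Thus $d(A,\Psi_0)\ge c_2\hgt(A)$ for every curve in $\alpha^{-1}(Y)$, and for such curves
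\begin{equation}\label{eqh2}
\hgt(A_n)\ge c_3\,p^{\rho n}\hgt(A).
\end{equation}

\emph{Intersection numbers.} Embed $\cala_g^*$ in projective space by a power of $\omega$. Choose a projective compactification $\bar C_n$ of $C_n$ on which $\alpha$ and $\beta$ extend to maps to $\cala_g^*$. Let $L$ and $L'$ be the pullbacks of $\mathcal O(1)$ by $\alpha$ and $\beta$, and let $\bar Y_n$ be the closure of $\alpha^{-1}(Y)$. Put $\ell=\dim C$ and $a=\dim Y$.

The bundles $L$ and $L'$ are globally generated. So any product of $\ell-1$ of them is represented by an effective one-cycle with no component in the boundary of $C_n$. By \eqref{eqh1}, the numbers $L^{\ell-i}L'^{\,i}$ increase with $i$. By \eqref{eqdegbeta},
\[
L^{\ell-a}L'^{\,a}\le L'^{\,\ell}\le c_4N_n\,p^{n(2g-f+1)} .
\]
We can reach $\bar Y$ from the closure of $C$ in $\ell-a$ steps, each of which takes a component of a proper hypersurface section. Pull these hypersurfaces back by $\alpha$. Since $L$ and $L'$ are nef,
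\[
L'^{\,a}\cdot\bar Y_n\le c_5\,L^{\ell-a}L'^{\,a}\le c_6N_n\,p^{n(2g-f+1)} .
\]
On the other hand, applying \eqref{eqh2} to one-cycles on $\bar Y_n$ in the same way gives
\[
L'^{\,a}\cdot\bar Y_n\ge(c_3p^{\rho n})^a\,L^a\cdot\bar Y_n=(c_3p^{\rho n})^aN_n\deg\bar Y .
\]
Letting $n$ tend to infinity, we find that $\rho a\le2g-f+1$.
\end{proof}

\end{document}
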